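\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,latexsym,amssymb,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remarks}[lemma]{Remarks}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\HH{\mathcal{H}}
\def\MM{\mathfrak{M}}
\def\Aut{{\rm Aut}}
\def\cl{{\rm cl}}
\def\tp{{\rm tp}}
\def\eps{\varepsilon}
\def\sub{\subseteq}

\begin{document}

\title[Stable $\omega$-categorical structures and finite models]{A stable $\omega$-categorical structure which is not pseudofinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{Primary 03C45, 03C13; Secondary 03C15, 03C35, 20B27}

\begin{abstract}
We show that there is a stable $\omega$-categorical structure which is not pseudofinite. This refutes the conjecture of Kim and Pillay that $\omega$-categorical simple theories are pseudofinite, and shows that the finite model theorem of Cherlin, Harrington and Lachlan does not extend from superstable to stable theories. We also give an example which is supersimple of finite rank, and one which is homogeneous in a finite relational language and does not have the strict order property. All three satisfy the same sentence, which has no finite models because of the rank of a matrix. The first two are obtained from a Hrushovski construction with unequal weights on two incidence relations.
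\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
A countably infinite structure $M$ is \textit{$\omega$-categorical} if it is the only countable model of its theory. Equivalently, the group $\Aut(M)$ is \textit{oligomorphic}: the number of its orbits on $M^n$ is finite for every $n$. The structure $M$ is \textit{pseudofinite} if each first-order sentence true in $M$ has a finite model.

A recurring question about oligomorphic groups is how far they resemble finite groups. For unitary representations the resemblance is close. These are completely reducible, by work of Tsankov \cite{Ts}, and Evans and Tsankov \cite{ET} deduced that every closed oligomorphic group has Kazhdan's property (T) (see \cite{Ib} for the extension to metric structures). For counting, the picture is mixed. The free subgroups constructed in \cite{ET} show that no infinite orbit carries an invariant finitely additive probability measure, so each has a paradoxical decomposition. However, there is never a \textit{definable} paradox of this kind. A definable injection of a definable set into itself is always onto, as the algebraic closure of a finite set is finite. In this paper we consider whether an $\omega$-categorical structure can nevertheless violate, definably, some other law of finite combinatorics; in other words, whether it can fail to be pseudofinite.

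One way in which this happens is familiar. A finite partial order has a maximal element, and it follows that an $\omega$-categorical structure with the strict order property is not pseudofinite. To our knowledge this has been the only obstruction, and there are strong results in the other direction. Following Zilber's work on totally categorical theories, Cherlin, Harrington and Lachlan \cite{CHL} proved that $\omega$-categorical $\omega$-stable structures are pseudofinite. By a theorem of Lachlan \cite{La}, this covers all superstable ones. The smoothly approximable structures of \cite{CH} are pseudofinite, and so are $\omega$-categorical structures with disjoint $n$-amalgamation for all $n$ \cite{Kr}. Kim and Pillay \cite{KP2} conjectured that every $\omega$-categorical simple theory is pseudofinite; see \cite{Kr} for a discussion. The question for stable theories has been open since Hrushovski \cite{Hr1} constructed a stable $\omega$-categorical structure which is not superstable. Our main result answers both negatively.

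\begin{theorem}\label{stable}
There is a stable $\omega$-categorical structure, in a finite relational language, which is not pseudofinite.
\end{theorem}

Such a structure cannot be superstable, so one might hope that the conjecture survives for supersimple theories. It does not.

\begin{theorem}\label{supersimple}
There is an $\omega$-categorical structure, in a finite relational language, which is supersimple of finite {\rm SU}-rank and is not pseudofinite.
\end{theorem}

If we ask only that there be no order, then the example can be taken to be finitely homogeneous.

\begin{theorem}\label{homogeneous}
There is a structure which is homogeneous in a finite relational language, does not have the strict order property, and is not pseudofinite.
\end{theorem}

A single sentence is responsible for all three results. Consider structures whose elements are divided by a unary predicate into a set $L$ of \textit{lines} and a set $P$ of \textit{points}, and which carry three relations $A,B,S\sub L\times P$. Let $\theta$ be the sentence which says:
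\begin{enumerate}
\item[($\theta_1$)] $A\cap B=\emptyset$;
\item[($\theta_2$)] for any distinct lines $\ell,m$ there is exactly one point $x$ with $A(\ell,x)$ and $B(m,x)$;
\item[($\theta_3$)] $S$ is the graph of a function $L\to P$ which is surjective and not injective.
\end{enumerate}

\begin{lemma}\label{nofinite}
The sentence $\theta$ has no finite model.
\end{lemma}

\begin{proof}
Suppose there is one, with $n$ lines. By ($\theta_3$) we have $n>|P|$ and $n\geq 2$. Regard $A$ and $B$ as real $L\times P$ matrices with entries $0,1$. By ($\theta_1$) and ($\theta_2$), $AB^{T}=J-I$, where $J$ is the $n\times n$ matrix with all entries $1$. The eigenvalues of $J-I$ are $n-1$ and $-1$, so it has rank $n$. Thus $n\leq|P|$, a contradiction.
\end{proof}

The argument is classical: ($\theta_1$) and ($\theta_2$) describe a partition of a complete digraph into complete bipartite pieces, and the bound $|L|\le |P|$ is the directed form of the Graham--Pollak theorem \cite{GP}. What we add is that, unlike the pigeonhole principle, this bound can fail in an $\omega$-categorical structure, and even in a stable one.

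For Theorems \ref{stable} and \ref{supersimple} we use Hrushovski's method of amalgamation with a predimension and a control function. The method, and the Baire category argument which chooses the irrational parameter, come from \cite{Hr1} (see \cite{Wa}). The proof of the independence theorem follows \cite{Hr2} and \cite{Ev1}. The new point is the choice of weights. A point has weight $5$, a line has weight $\lambda$, and instances of $A$, $B$, $S$ cost $3$, $2$, $5$ respectively. As $3+2=5$, the points required by ($\theta_2$) can be added at no cost. If $\lambda>5$, then $S$ can have infinite fibres. If $\lambda<2\cdot 3$, then the uniqueness in ($\theta_2$) survives amalgamation. These requirements are compatible only because $A$ and $B$ have different costs.

Hrushovski constructions were already known to lack some features of finite structures. They can have non-amenable automorphism groups \cite{EHN}, and certain supersimple ones are not measurable in the sense of Macpherson and Steinhorn \cite{Ev2,Mar}. These results do not decide pseudofiniteness, as the sizes of definable sets in finite models need not behave in any uniform way. Lemma~\ref{nofinite} makes no assumption about such sizes.

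The predimension is set up in Section~2 and the structures are built in Section~3. Section~4 contains the proofs of Theorems \ref{stable} and \ref{supersimple}. Theorem~\ref{homogeneous} is proved in Section~5, which also lists some questions that remain open.

\subsection*{Notation}
A subset of a structure is given the induced structure. We write $aC$ for the union of a set $C$ and the set of entries of a tuple $a$, and $a\equiv_C a'$ if $a,a'$ have the same type over $C$. The letters $\ell,m$ denote lines and $x,y$ denote points.

\subsection{Background}
Let $T$ be a complete theory in a countable language. It is \textit{stable} if, for some infinite $\kappa$, there are at most $\kappa$ types of finite tuples over each set of size $\kappa$. It has the \textit{strict order property} if some formula defines a strict partial order on tuples which has infinite chains. Stable theories are simple, and simple theories do not have the strict order property. To recognise simple theories we use the following, which is \cite[Theorem~4.2]{KP1}.

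\begin{theorem}\label{KP}
Suppose that in a large saturated model of $T$ we have an automorphism-invariant relation `$a$ is independent from $E$ over $C$', for finite tuples $a$ and small sets $C\sub E$, which satisfies finite character, local character, symmetry, transitivity and extension. Suppose also that the following holds for every model $N$: if $b$ is independent from $Nc$ over $N$, $a_1\equiv_N a_2$, and $a_1,a_2$ are independent over $N$ from $Nb$, $Nc$ respectively, then there is $a$, independent from $Nbc$ over $N$, with $a\equiv_{Nb}a_1$ and $a\equiv_{Nc}a_2$. Then $T$ is simple and the relation is non-forking.
\end{theorem}

The last hypothesis is the \textit{independence theorem}. A simple theory is \textit{supersimple} if every type of a finite tuple is independent over some finite subset of its domain.

\section{Predimension and closure}

We work with structures in the language of $\theta$. An instance of $A$, $B$ or $S$ is called a \textit{link}, and has \textit{weight} $3$, $2$ or $5$ respectively.

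\begin{definition}
A structure is a \textit{configuration} if:
\begin{enumerate}
\item[(C1)] $A\cap B=\emptyset$;
\item[(C2)] for each line $\ell$ there is at most one point $x$ with $S(\ell,x)$;
\item[(C3)] for distinct lines $\ell,m$ there is at most one point $x$ with $A(\ell,x)$ and $B(m,x)$.
\end{enumerate}
When they exist, the points in (C2) and (C3) are denoted by $s(\ell)$ and $\pi(\ell,m)$. The configuration is \textit{complete} if they always exist.
\end{definition}

Fix a real number $\lambda$ with $5<\lambda<6$. The \textit{predimension} of a finite structure $Y$ is
\[
\delta(Y)=\lambda|L(Y)|+5|P(Y)|-3|A(Y)|-2|B(Y)|-5|S(Y)|.
\]
For finite subsets $X,Y$ of a structure we have
\begin{equation}\label{submod}
\delta(X\cup Y)=\delta(X)+\delta(Y)-\delta(X\cap Y)-r(X,Y),
\end{equation}
where $r(X,Y)\geq 0$ is the total weight of the links between $X\setminus Y$ and $Y\setminus X$. A finite subset $C$ of a structure $Z$ is \textit{closed} in $Z$, written $C\leq Z$, if $\delta(Y)>\delta(C)$ for all finite $Y$ with $C\subsetneq Y\sub Z$.

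\begin{lemma}\label{basic}
Let $Z$ be a finite structure.
\begin{enumerate}
\item[(i)] If $C\leq Z$ and $Y\sub Z$, then $C\cap Y\leq Y$.
\item[(ii)] If $C\leq D\leq Z$, then $C\leq Z$.
\item[(iii)] Each $X\sub Z$ is contained in a smallest closed set $\cl(X)$. This is the largest of the supersets of $X$ on which $\delta$ is minimal.
\item[(iv)] If $C\leq Z$, then $C$ contains every point whose links to $C$ have total weight at least $5$, and every line with two $A$-links to $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $C\cap Y\subsetneq Y'\sub Y$, then \eqref{submod} gives
\[
\delta(Y')-\delta(C\cap Y)\geq\delta(C\cup Y')-\delta(C)>0.
\]

(ii) If $C\subsetneq Y\sub Z$, then $\delta(Y)\geq\delta(Y\cap D)\geq\delta(C)$ by (i), and at least one of the inequalities is strict.

(iii) By \eqref{submod}, the supersets of $X$ on which $\delta$ is minimal are closed under unions. The largest of them, $K$, is clearly closed. If $X\sub C\leq Z$, then $C\cap K\leq K$ and $\delta(C\cap K)\geq\delta(K)$, so $K\sub C$.

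(iv) Adding such an element to $C$ would not increase $\delta$, as $\lambda<6$.
\end{proof}

By (iv), a closed subset of a complete configuration is complete.

For $n\in\N$, let $\eta(n)$ be the least positive number of the form $i\lambda-j$, where $i,j\in\Z$ and $0\leq i\leq n$. Note that $\eta$ is non-increasing, and that if $C\leq Y$, $C\neq Y$ and $Y$ has $n$ lines, then $\delta(Y)\geq\delta(C)+\eta(n)$. We say that $\lambda$ is \textit{admissible} if $\sum_{k\geq1}\eta(3^k)=\infty$.

\begin{lemma}\label{admissible}
Every rational number in $(5,6)$ is admissible, and there are admissible irrational numbers.
\end{lemma}

\begin{proof}
If $\lambda=p/q$, then $\eta(n)\geq 1/q$ for all $n$. Now suppose $\lambda=p/q-\eps$, where $0<\eps<1/(2q3^K)$, and let $0\le i\leq 3^K$. If $i\lambda-j>0$, then $ip/q-j$ is positive, hence at least $1/q$, and so $i\lambda-j\geq 1/(2q)$. Therefore $\sum_{k=1}^K\eta(3^k)\geq K/(2q)$. As $K$ is arbitrary, it follows that for each $t$, the set of $\lambda$ for which the sum exceeds $t$ contains an open interval immediately to the left of each rational. So these sets have dense interior in $(5,6)$, and the admissible numbers are comeagre.
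\end{proof}

From now on $\lambda$ is admissible. For $n\geq 1$ let
\[
f(n)=5+\sum_{k\geq 1,\ 3^k\leq n}\eta(3^{k+1}).
\]
Then $f$ is non-decreasing and unbounded, $f(1)=5$, and
\begin{equation}\label{control}
f(N)\leq f(n)+\eta(N)\quad\mbox{whenever } n\leq N\leq 3n.
\end{equation}
Indeed, at most one $k$ satisfies $n<3^k\leq N$, and for this $k$ we have $3^{k+1}>N$.

\begin{definition}
A finite structure is \textit{controlled} if $\delta(Y)>f(|L(Y)|)$ for every subset $Y$ which contains a line. We denote by $\K$ the class of finite, controlled, complete configurations.
\end{definition}

In a controlled structure, $\delta$ is non-negative, the empty set is closed, and every point is closed.

\begin{lemma}\label{bounded}
For each $t\in\N$ there is $\beta(t)\in\N$ such that, if $Z\in\K$ and $X\sub Z$ has $t$ elements, then $|\cl(X)|\leq\beta(t)$.
\end{lemma}

\begin{proof}
Let $C=\cl(X)$ have $n$ lines. As $\delta(C)\leq\delta(X)\leq 6t$, either $n=0$ or $f(n)<6t$. So $n$ is bounded in terms of $t$. If $x\in C\setminus X$ is a point, then $\delta(C\setminus\{x\})\geq\delta(C)$, so the links from $x$ to $C$ have total weight at least $5$. If the total is exactly $5$, then $x$ is of the form $s(\ell)$ or $\pi(\ell,m)$ with $\ell,m\in C$, and there are at most $n^2$ such points. If there are $u$ points for which the total is at least $6$, then these together with the lines of $C$ form a set with predimension at most $6n-u$. Thus $u\leq 6n$, and $|C|\leq t+n^2+7n$.
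\end{proof}

\section{Constructing $\omega$-categorical models of $\theta$}

\begin{theorem}\label{generic}
For each admissible $\lambda$ there is a countable complete configuration $M_\lambda$ with the following properties.
\begin{enumerate}
\item[(i)] $M_\lambda$ is the union of a chain $Z_0\leq Z_1\leq\cdots$ of members of $\K$.
\item[(ii)] If $C\leq M_\lambda$ and $C\leq D\in\K$, then $D$ embeds over $C$ as a closed subset of $M_\lambda$.
\item[(iii)] Every isomorphism between finite closed subsets of $M_\lambda$ extends to an automorphism.
\item[(iv)] $M_\lambda$ is $\omega$-categorical and satisfies $\theta$.
\end{enumerate}
\end{theorem}

The main step is the amalgamation property. We prepare for this with two lemmas, which will be used again in Section~4.

\begin{lemma}\label{union}
Suppose a finite structure $U$ is the union of at most three closed subsets $U_i$, each of which is controlled. Then $U$ is controlled.
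\end{lemma}

\begin{proof}
Suppose $Y\sub U$ has $N\geq1$ lines. Choose $i$ so that $Y_i=Y\cap U_i$ has $n\geq N/3$ lines. If $Y=Y_i$ there is nothing to prove. Otherwise, as $Y_i\leq Y$, inequality \eqref{control} gives
\[
\delta(Y)\geq\delta(Y_i)+\eta(N)>f(n)+\eta(N)\geq f(N).\qedhere
\]
\end{proof}

The \textit{free completion} $U^*$ of a configuration $U$ is formed as follows. For each line $\ell$ for which $s(\ell)$ does not exist, we add a new point whose only link is an $S$-link to $\ell$. For each ordered pair of distinct lines $\ell,m$ for which $\pi(\ell,m)$ does not exist, we add a new point whose only links are an $A$-link to $\ell$ and a $B$-link to $m$. No lines are added, so $U^*$ is a complete configuration.

\begin{lemma}\label{completion}
Let $U$ be a finite controlled configuration. Then $U^*\in\K$, $\delta(U^*)=\delta(U)$, and the closure of $U$ in $U^*$ is $U^*$. If $C\leq U$ is complete, then $C\leq U^*$.
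\end{lemma}

\begin{proof}
The links at each new point have total weight $5$. So for $Y\sub U^*$ we have $\delta(Y)\geq\delta(Y\cap U)$, with equality exactly when $Y$ contains all lines linked to its new points. This gives the first sentence. For the second, suppose $C\subsetneq Y\sub U^*$. If $Y\cap U\neq C$, then $\delta(Y)\geq\delta(Y\cap U)>\delta(C)$. If $Y\cap U=C$, then $Y$ contains a new point. As $C$ is complete, this point is linked to a line outside $C$, and again $\delta(Y)>\delta(C)$.
\end{proof}

\begin{proposition}\label{amalgam}
Suppose $Z_1,Z_2\in\K$ have a common closed substructure $Z_0=Z_1\cap Z_2$. Let $U$ be the structure on $Z_1\cup Z_2$ whose links are those of $Z_1$ and those of $Z_2$. Then $U$ is a controlled configuration, $U^*\in\K$, and $Z_1,Z_2\leq U^*$.
\end{proposition}

\begin{proof}
If $Z_1\subsetneq Y\sub U$, then $\delta(Y)-\delta(Z_1)=\delta(Y\cap Z_2)-\delta(Z_0)>0$. So $Z_1\leq U$, and similarly $Z_2\leq U$. By Lemma~\ref{union}, $U$ is controlled.

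Condition (C1) is clear. Condition (C2) holds because a point with an $S$-link to a line of $Z_i$ is in $Z_i$, by Lemma~\ref{basic}(iv). For (C3), suppose that distinct points $x,y$ are both $A$-linked to $\ell$ and $B$-linked to $m$. If $\ell,m$ were in the same $Z_i$, then $x,y$ would be in $Z_i$ too, which is impossible. So one of $\ell,m$ is in $Z_1\setminus Z_0$ and the other is in $Z_2\setminus Z_0$. As $x,y$ are linked to both, they are in $Z_0$. But then $\ell$ has two $A$-links to the closed set $Z_0$, so $\ell\in Z_0$, a contradiction.

Thus $U$ is a configuration and Lemma~\ref{completion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
The class $\K$ has countably many isomorphism types and contains all closed subsets of its members. The empty structure is closed in every member. So by Lemma~\ref{basic} and Proposition~\ref{amalgam}, the usual Fra\"{\i}ss\'e construction with closed embeddings (see \cite{Wa}) produces a structure $M_\lambda$ satisfying (i) and (ii), and (iii) follows by back-and-forth. By (i), $M_\lambda$ is a complete configuration, so it satisfies ($\theta_1$) and ($\theta_2$), and $S$ is the graph of a function.

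The structure $\{\ell,x\}$ with the single link $S(\ell,x)$ has predimension $\lambda>5$. So it is in $\K$, and $\{x\}$ is closed in it. Amalgamating two copies over $\{x\}$, we obtain $D\in\K$ with $\{x\}\leq D$, in which $x$ is the image under $s$ of two different lines. Every point of $M_\lambda$ is closed, so (ii) gives ($\theta_3$). In particular, $M_\lambda$ is infinite, by Lemma~\ref{nofinite}.

Finally, by Lemma~\ref{bounded} every $t$-tuple from $M_\lambda$ lies in a closed set of size at most $\beta(t)$. The language is finite, so (iii) shows that $\Aut(M_\lambda)$ has finitely many orbits on $t$-tuples. Hence $M_\lambda$ is $\omega$-categorical.
\end{proof}

\begin{remarks}
Every finite closed subset of $M_\lambda$ satisfies ($\theta_1$) and ($\theta_2$), and has at least as many points as lines. The surjectivity of $s$ appears only in the limit. It does not conflict with the finiteness of algebraic closure, as the fibres of $s$ are infinite.
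\end{remarks}

\section{Stability and supersimplicity}

Let $\MM$ be a large saturated elementary extension of $M_\lambda$. By $\omega$-categoricity, the type of any finite tuple from $\MM$ is realised in $M_\lambda$, and being closed is a property of the type of a finite tuple. So each finite $X\sub\MM$ has a finite closure $\cl(X)\leq\MM$, described as in Lemma~\ref{basic}(iii), and Theorem~\ref{generic}(ii) holds in $\MM$. We call an arbitrary subset of $\MM$ \textit{closed} if it contains the closures of its finite subsets. These closures can be computed inside the subset, so by Theorem~\ref{generic}(iii):
\begin{equation}\label{elementary}
\mbox{any isomorphism between closed subsets of $\MM$ is elementary.}
\end{equation}

For finite $X$ let $d(X)=\delta(\cl(X))$, the minimum of $\delta$ on finite supersets of $X$. Then $d$ is monotone, and it is submodular by \eqref{submod}. So for a finite tuple $a$, the number $d(a/C)=d(aC)-d(C)$ is non-negative, and does not increase when the finite set $C$ is enlarged. For infinite $C$ we define $d(a/C)$ to be the infimum of its values on the finite subsets of $C$.

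If $W$ is finite and disjoint from $X$, let $\delta(W/X)$ be the infimum of $\delta(W\cup X_0)-\delta(X_0)$ over finite $X_0\sub X$. This is $\delta(W)$ minus the total weight of the links between $W$ and $X$.

\subsection{The irrational case}
The next lemma says that when $\lambda$ is irrational, the only extensions which cost nothing are those which are forced by completeness.

\begin{lemma}\label{zero}
Let $\lambda$ be irrational. Suppose $X\sub\MM$ contains $s(\ell)$ for each of its lines $\ell$, and $\delta(W/X)\geq0$ for all finite $W\sub\MM\setminus X$. Let
\[
X'=X\cup\{\pi(\ell,m):\ell,m\in L(X),\ \ell\neq m\}.
\]
Then $X'$ is closed, and is isomorphic over $X$ to the free completion $X^*$.
\end{lemma}

\begin{proof}
If $x=\pi(\ell,m)\in X'\setminus X$, then $\delta(\{x\}/X)\geq 0$, so the links to $\ell$ and $m$ are the only links from $x$ to $X$. This shows that $X'\cong X^*$, and that $\delta(W'/X)=0$ for all finite $W'\sub X'\setminus X$.

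Let $W\sub\MM\setminus X'$ be finite and non-empty. For $W'$ as above,
\[
\delta(W/X\cup W')=\delta(W\cup W'/X)-\delta(W'/X)\geq 0,
\]
and so $\delta(W/X')\geq0$. We claim that the inequality is strict. The number $\delta(W/X')$ has the form $i\lambda-j$, where $i=|L(W)|$ and $j\in\Z$. If it is zero, then $W$ consists of points. So it is the sum of the non-negative numbers $\delta(\{x\}/X')$ for $x\in W$, and each of these is zero. The only ways of writing $5$ as a sum of weights are $5$ and $3+2$. Thus each $x\in W$ is of the form $s(\ell)$ or $\pi(\ell,m)$ with $\ell,m\in X$. This puts $x$ in $X'$, and the claim is proved.

Now let $X_0\sub X'$ be finite, $K=\cl(X_0)$ and $W=K\setminus X'$. Then
\[
\delta(W/X')\leq\delta(K)-\delta(K\cap X')\leq 0,
\]
so $W$ is empty. Hence $X'$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
Let $\lambda$ be admissible and irrational. By Lemma~\ref{nofinite} and Theorem~\ref{generic}, it remains to show that $M_\lambda$ is stable.

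Let $C\sub\MM$ be an infinite closed set, $a$ a finite tuple, and $d_0=d(a/C)$. Choose an increasing sequence of finite sets $F_n\sub C$ with $d(a/F_n)\to d_0$. Put $D_n=\cl(aF_n)$ and $C_n=D_n\cap C$. Then $C_n$ is closed, $F_n\sub C_n$ and $D_n=\cl(aC_n)$. Therefore
\[
\delta(D_n)-\delta(C_n)=d(a/C_n)\to d_0.
\]
Let $D=\bigcup_nD_n$ and $X=D\cup C$.

Suppose $E$ is a finite closed set with $C_n\sub E\sub C$, and $W\sub\MM\setminus X$ is finite. As $D_n\cap E=C_n$, equation \eqref{submod} gives
\begin{equation}\label{key}
\begin{split}
d_0\leq d(a/E)&\leq\delta(D_n\cup E\cup W)-\delta(E)\\
&=d(a/C_n)-r(D_n,E)+\delta(W/D_n\cup E).
\end{split}
\end{equation}

\smallskip
\noindent\textit{Claim 1:\/} There are no links between $D\setminus C$ and $C\setminus D$.

Otherwise, for all large $n$ we can choose $E$ with $r(D_n,E)\geq2$. Taking $W=\emptyset$ in \eqref{key} gives $d_0\leq d(a/C_n)-2$ for all large $n$, which is false.

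\smallskip
\noindent\textit{Claim 2:\/} $\delta(W/X)\geq0$ for all finite $W\sub\MM\setminus X$.

Let $X_0\sub X$ be finite. For all large $n$ we can choose $E$ with $X_0\sub D_n\cup E$, and then \eqref{key} gives $d_0\leq d(a/C_n)+\delta(W/X_0)$. Letting $n\to\infty$, we obtain $\delta(W/X_0)\geq0$.

\smallskip
As $D$ and $C$ are closed, $X$ contains $s(\ell)$ for each of its lines. So by Claim~2, Lemma~\ref{zero} applies to $X$. Together with \eqref{elementary}, it shows that $\tp(a/C)$ is determined by the isomorphism type of $(X,a)$ over $C$. By Claim~1, this is in turn determined by the countable set $D\cap C$ and the isomorphism type over $D\cap C$ of the countable structure $(D,a)$. There are therefore at most $|C|^{\aleph_0}$ types over $C$. Every infinite set is contained in a closed set of the same size, so $M_\lambda$ is stable.
\end{proof}

\subsection{The rational case}
Now let $\lambda=11/2$, so that $d$ takes values in $\frac12\N$. For $C\sub E$, say that $a$ is \textit{independent from $E$ over $C$} if $d(a/E)=d(a/C)$. We first prove the independence theorem over finite closed sets.

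\begin{proposition}\label{three}
Let $Z_0\leq\MM$ be finite. Suppose that $b$ is independent from $Z_0c$ over $Z_0$, that $a_1\equiv_{Z_0}a_2$, and that $a_1,a_2$ are independent over $Z_0$ from $Z_0b$, $Z_0c$ respectively. Then there is $a$ with $a\equiv_{Z_0b}a_1$, $a\equiv_{Z_0c}a_2$ and $d(a/Z_0bc)=d(a_1/Z_0)$.
\end{proposition}

\begin{proof}
Let $Z_1=\cl(Z_0b)$ and $Z_2=\cl(Z_0c)$. Take copies $Z_{12}$, $Z_{13}$, $Z_{23}$ of $\cl(Z_0bc)$, $\cl(Z_0ba_1)$, $\cl(Z_0ca_2)$. We glue these along $Z_1$ and $Z_2$, and along a set $Z_3$ obtained by identifying $\cl(Z_0a_1)$ with $\cl(Z_0a_2)$ by an isomorphism over $Z_0$ taking $a_1$ to $a_2$.

For each $i<j$, independence means that
\[
\delta(Z_{ij})=\delta(Z_i)+\delta(Z_j)-\delta(Z_0).
\]
On the other hand, $\delta(Z_{ij})\leq\delta(Z_i\cup Z_j)$, and $Z_0$ is closed. Comparing with \eqref{submod}, we find that in $Z_{ij}$:
\begin{enumerate}
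\item[(a)] $Z_i\cap Z_j=Z_0$, and there are no links between $Z_i\setminus Z_0$ and $Z_j\setminus Z_0$;
\item[(b)] $\delta(Y)\geq\delta(Z_i\cup Z_j)$ whenever $Z_i\cup Z_j\sub Y\sub Z_{ij}$.
\end{enumerate}
So the gluing gives a structure $U=Z_{12}\cup Z_{13}\cup Z_{23}$ in which any two of the three pieces meet in the corresponding $Z_i$, and whose links are those of the pieces. By inclusion--exclusion, for $Y\sub U$ we have
\begin{equation}\label{incl}
\delta(Y)=\sum_{i<j}\delta(Y\cap Z_{ij})-\sum_{i=1}^3\delta(Y\cap Z_i)+\delta(Y\cap Z_0).
\end{equation}

\smallskip
\noindent\textit{Claim 1:\/} Each $Z_{ij}$ is closed in $U$.

By symmetry we may consider $Z_{12}$. Let $Z_{12}\subsetneq Y\sub U$, and write $Y_{13},Y_{23},Y_3$ for the intersections of $Y$ with $Z_{13},Z_{23},Z_3$. By symmetry again, we may assume $Y_{13}\neq Z_1$. We have $Y_{23}\cap(Z_2\cup Z_3)=Z_2\cup Y_3$, so \eqref{submod} and (b) give
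\[
\delta(Y_{23})-\delta(Z_2\cup Y_3)\geq\delta(Y_{23}\cup Z_3)-\delta(Z_2\cup Z_3)\geq0.
\]
By (a), this says $\delta(Y_{23})\geq\delta(Z_2)+\delta(Y_3)-\delta(Z_0)$. Substituting into \eqref{incl}, we obtain $\delta(Y)-\delta(Z_{12})\geq\delta(Y_{13})-\delta(Z_1)>0$.

\smallskip
\noindent\textit{Claim 2:\/} $U$ is a configuration.

Condition (C1) is clear, and (C2) follows from Claim~1 and Lemma~\ref{basic}(iv). Suppose that distinct points $x,y$ are both $A$-linked to $\ell$ and $B$-linked to $m$. It is enough to show that $\ell,m$ lie in a common piece, as then $x,y$ lie in that piece too, which is impossible.

Suppose first that no piece contains both $x$ and $y$. Every link lies in a piece, so each of $\ell,m$ lies in two pieces, and they have a piece in common.

Suppose instead that $x,y\in Z_{12}$, say. Then $\ell\in Z_{12}$ by Lemma~\ref{basic}(iv), so we may assume $m\notin Z_{12}$. If the links from $m$ to $x$ and to $y$ lie in a common piece, then this piece contains $x,y$ and hence $\ell$, as required. If not, we may assume that the first lies in $Z_{13}$ and the second in $Z_{23}$. Then $m\in Z_3\setminus Z_0$ and $x\in Z_1$, so $x\in Z_0$ by (a). But then both links lie in $Z_{23}$.

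\smallskip
By Claim~1 and Lemma~\ref{union}, $U$ is controlled. So by Lemma~\ref{completion}, $U^*\in\K$ and each $Z_{ij}$ is closed in $U^*$. Embed $U^*$ as a closed subset of $\MM$, taking $Z_{12}$ to $\cl(Z_0bc)$ in the given way, and let $a$ be the image of the tuple of $Z_3$ corresponding to $a_1$ and $a_2$. By \eqref{elementary}, $a\equiv_{Z_0b}a_1$ and $a\equiv_{Z_0c}a_2$. The closure of $Z_0abc$ contains the image of each $Z_{ij}$, so it is the image of $U^*$. Using \eqref{incl},
\[
d(a/Z_0bc)=\delta(U)-\delta(Z_{12})=\delta(Z_3)-\delta(Z_0)=d(a_1/Z_0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{supersimple}]
By Lemma~\ref{nofinite} and Theorem~\ref{generic}, it remains to show that $M_{11/2}$ is supersimple of finite rank. We check the hypotheses of Theorem~\ref{KP}.

Invariance, finite character and transitivity are immediate. As the values of $d$ are discrete, $d(a/C)=d(a/C_0)$ for all sufficiently large finite $C_0\sub C$. This gives local character, with a finite base. It also reduces symmetry to the identity
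\[
d(a/C)-d(a/Cb)=d(b/C)-d(b/Ca)
\]
for finite $C$.

For the remaining two properties, note that for finite $F$, the condition $d(a/F)\geq t$ depends only on the type of $aF$. So by $\omega$-categoricity it is expressed by a formula, and we can use compactness.

To prove extension, let $C\sub E$ and $t=d(a/C)$. Take finite sets $C_0\sub C$ and $E_0\sub E$ with $C_0\sub E_0$ and $d(a/C_0)=t$. Amalgamate $\cl(aC_0)$ with $\cl(E_0)$ over $\cl(C_0)$ as in Proposition~\ref{amalgam}, and embed the result as a closed subset of $\MM$ over $\cl(E_0)$. By Lemma~\ref{completion}, the image $a'$ of $a$ satisfies $a'\equiv_{C_0}a$ and $d(a'/E_0)=t$. By compactness there is $a'\equiv_Ca$ with $d(a'/E)=t$.

Finally, suppose the hypotheses of the independence theorem hold over a model $N$. Then they hold over every sufficiently large finite closed $Z_0\sub N$, with $d(a_1/Z_0)=d(a_1/N)$. The conclusion over $N$ follows from Proposition~\ref{three} and compactness.

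Thus the theory is simple and our relation is non-forking. A forking extension lowers $d$ by at least $1/2$, so the theory is supersimple and the SU-rank of a tuple $a$ is at most $2d(a)$.
\end{proof}

\section{A finitely homogeneous example}

Without a predimension, we need another way of preserving (C3) under amalgamation. We use a graph on the points, in which $A$ picks out cliques and $B$ picks out independent sets. Such pairs of families are familiar from the clique versus stable set problem of Yannakakis \cite{Ya}.

Let $\HH$ be the class of finite complete configurations, equipped with a graph on the set of points, in which distinct points with a common $A$-line are adjacent and distinct points with a common $B$-line are non-adjacent. Here a \textit{common $A$-line} of $x,y$ is a line $A$-linked to both, and similarly for $B$.

Suppose $D_1,\ldots,D_k\in\HH$ are such that any two induce the same structure on their intersection. By a \textit{fact} we mean a link, an edge or a non-edge of one of the $D_i$. An \textit{obstruction} is a set of facts about two distinct points $x,y$, of one of the following kinds:
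\begin{enumerate}
\item[(O1)] $S(\ell,x)$ and $S(\ell,y)$, for some $\ell$;
\item[(O2)] an edge $xy$ or a common $A$-line, together with a non-edge $xy$ or a common $B$-line.
\end{enumerate}
So an obstruction consists of at most four facts.

\begin{lemma}\label{glue}
There is $D\in\HH$ having all of the $D_i$ as substructures if and only if there is no obstruction. If $k=2$ and $D_1\cap D_2$ is complete, then there is no obstruction.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose it holds. The union $U$ of the $D_i$, with their links, satisfies (C1) as the $D_i$ agree on intersections. It satisfies (C2) and (C3) as there is no obstruction. Let $D=U^*$, and declare distinct points to be adjacent if they form an edge of some $D_i$ or have a common $A$-line. For points of $U$, the absence of (O2) shows that non-edges of the $D_i$ are preserved, and that points with a common $B$-line are non-adjacent. A new point which has a $B$-link is of the form $\pi(\ell,m)$. Its neighbours are all $A$-linked to $\ell$, so none of them is $B$-linked to $m$. Thus $D\in\HH$.

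Now let $k=2$ and suppose $D_0=D_1\cap D_2$ is complete. In an obstruction (O1), the two facts must come from different $D_i$. Then $\ell\in D_0$ and $x=s(\ell)=y$, a contradiction. Consider an obstruction (O2). Suppose first that $x,y\in D_1$, say. A fact about $x$ or $y$ which comes from $D_2$ requires that point to be in $D_0$. So a common $A$-line, in either $D_1$ or $D_2$, makes $xy$ an edge of $D_1$, and a common $B$-line makes it a non-edge. This is a contradiction. Suppose instead that $x\in D_1\setminus D_0$ and $y\in D_2\setminus D_0$. Then the obstruction consists of a common $A$-line $\ell$ and a common $B$-line $m$, both in $D_0$. But then $x=\pi(\ell,m)\in D_0$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homogeneous}]
By Lemma~\ref{glue}, $\HH$ has the disjoint amalgamation property. Let $H$ be its Fra\"{\i}ss\'e limit, where we regard $s$ and $\pi$ as functions, so that substructures are complete. As in the proof of Theorem~\ref{generic}, $H$ satisfies $\theta$. So it is not pseudofinite.

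The substructure generated by a tuple consists of its entries and the points $s(\ell)$ and $\pi(\ell,m)$, for lines $\ell,m$ in the tuple. Up to renaming variables there are finitely many atomic formulas in such terms, each having at most four variables, and they determine the isomorphism type of this substructure. If we take them as the basic relations, then $H$ becomes homogeneous in a finite relational language.

Suppose, for a contradiction, that some formula defines a strict partial order $<$ on tuples with infinite chains. Then there is an indiscernible sequence $a_0<a_1<\cdots$. Let $Z,Z'$ be the substructures generated by $a_0,a_1$. By indiscernibility, the isomorphism $Z\to Z'$ taking $a_0$ to $a_1$ is the identity on $C=Z\cap Z'$.

For $i\in\Z/5\Z$, let $D_i$ be a copy over $C$ of the substructure generated by $Z\cup Z'$. Identify the copy of $Z'$ in $D_i$ with the copy of $Z$ in $D_{i+1}$ using this isomorphism, and make no other identifications. If we omit any one of the $D_i$, then the other four are arranged in a path, each meeting the union of its predecessors in a copy of $Z$. By three applications of disjoint amalgamation, they are substructures of a member of $\HH$. So there is no obstruction among their facts. As an obstruction involves at most four facts, there is no obstruction at all.

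By Lemma~\ref{glue}, all five $D_i$ are substructures of some $D\in\HH$. Embedding $D$ in $H$ and using homogeneity, we obtain tuples with
\[
b_0<b_1<b_2<b_3<b_4<b_0,
\]
which is impossible.
\end{proof}

\begin{remarks}
(1) Our structures were designed to satisfy $\theta$. The argument does not decide whether Hrushovski's original pseudoplane \cite{Hr1} is pseudofinite.

(2) The uniqueness in ($\theta_2$) makes algebraic closure non-trivial in all of the examples. We do not know whether an $\omega$-categorical structure with trivial algebraic closure and without the strict order property can fail to be pseudofinite while also having free amalgamation. In particular, Cherlin's question \cite{Ch} about the generic triangle-free graph is untouched. Nor do we know whether Theorems \ref{supersimple} and \ref{homogeneous} can be combined.

(3) The theory of an infinite pseudofinite structure is not finitely axiomatizable, and this is how non-finite axiomatizability is proved in \cite{CHL}. Macpherson \cite{Mac} showed that a finitely axiomatizable $\omega$-categorical theory with trivial algebraic closure has the strict order property. Theorem~\ref{stable} shows that the hypothesis on algebraic closure cannot be removed by producing finite models, even for stable theories.
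\end{remarks}

\end{document}
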